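\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}{Conjecture}
\theoremstyle{remark}\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\R}{\mathbb{R}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bl}{\mathbf{l}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\divg}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title[Null shells in anti-de Sitter space]{Penrose inequality for null shells in anti-de Sitter space}
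\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the sharp Penrose inequality for axially symmetric null shells in four-dimensional anti-de Sitter space, for cross sections of every shape and area. Without symmetry, we prove it for every area if the rays of the shell have impact parameter at most $4/3$ of the anti-de Sitter radius, and for every shell if the area radius is at least the anti-de Sitter radius. Equality characterizes centered round spheres.
\end{abstract}

\maketitle

\section{Introduction}\label{sec-1}

The Penrose inequality bounds the mass of a spacetime from below by the area of its horizon. Its first form came from a thought experiment of Penrose \cite{Pen73}, in which a shell of null dust falls in from infinity and traps a surface. The interior of the shell is undisturbed, so the inequality becomes a statement about surfaces in the background spacetime. The survey \cite{Mar09} gives an account of the subject.

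We consider a negative cosmological constant, normalized so that the anti-de Sitter radius is $1$. The background is $\R\times\R^3$ with the metric
\[
-V^2dt^2+V^{-2}dR^2+R^2g_{\bS^2},\qquad R=|x|,\quad V=\sqrt{1+R^2},
\]
and we put $\xi=\partial_t$. Let $S$ be a smooth embedded spacelike $2$-sphere. Let $k,\ell$ be future-directed null normals of $S$ with
\[
\la k,\xi\ra=-1,\qquad \la k,\ell\ra=-2 .
\]
We call $S$ \emph{null convex} if the two normal directions can be labeled so that
\[
\chi(U,U):=-\la D_Uk,U\ra\geq0\qquad\text{for all }U\in TS .
\]
This says that the null geodesics tangent to $k$ reach $S$ from past infinity without focal points. They generate the \emph{shell} $\cN$. We write
\[
E=\int_S\theta_\ell\,dA,\qquad |S|=4\pi r^2,
\]
where $\theta_\ell=\divg_S\ell$. If the density of the dust is chosen to make $S$ marginally trapped, then the shell has energy $E/16\pi$.

In Minkowski space the expected inequality is $E\geq8\pi r$. For a surface in a time slice this is the Minkowski inequality for convex bodies, as Gibbons observed \cite{Gib97}. Tod treated sections of a light cone \cite{Tod85}, and Mars and Soria proved further cases \cite{MS12}. Brendle and Wang studied the problem in the Schwarzschild background \cite{BW14}.

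In anti-de Sitter space the time slices are copies of $\mathbb H^3$, and a surface in a time slice has $E=\int_SVH\,dA$, where $H$ is its mean curvature. Building on the work of Brendle, Hung and Wang \cite{BHW16}, de Lima and Gir\~ao obtained the sharp bound in this case.

\begin{thm}[\cite{dLG16}]\label{thm-dLG}
Let $S\subset\mathbb H^3$ be a star-shaped, strictly mean convex surface of area $4\pi r^2$. Then
\[
\int_SVH\,dA\geq8\pi r(1+r^2),
\]
with equality only for geodesic spheres centered at the origin.
\end{thm}

The right side is $16\pi$ times the mass of the Schwarzschild--anti-de Sitter black hole with horizon radius $r$. A trapped cross section of a shell need not lie in a time slice. The Penrose inequality with negative cosmological constant (see \cite{Gib99,Mar09}) therefore predicts the following.

\begin{conj}\label{conj}
Every null convex surface in anti-de Sitter space satisfies $E\geq8\pi r(1+r^2)$.
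\end{conj}

Theorem \ref{thm-dLG} is proved by inverse mean curvature flow in the slice, and that proof does not apply to general cross sections. There is also no scaling to normalize the area. The range $r<1$ is the more delicate one. There the tangent lines of $8\pi r(1+r^2)$, as a function of $|S|$, are positive at $|S|=0$, so no linear inequality between energy and area can give the result.

The \emph{impact parameter} of a null geodesic is the minimum of $R$ along the complete geodesic. We call $\cN$ \emph{axially symmetric} if a rotation field $\mathbf e\times x$, with $\mathbf e\neq0$, is tangent to $\cN$. The cross section $S$ is not required to share this symmetry.

\begin{thm}\label{main thm}
Let $S$ be a null convex surface in anti-de Sitter space. Assume one of the following:
\begin{enumerate}
\item[(i)] the shell $\cN$ is axially symmetric;
\item[(ii)] every generator of $\cN$ has impact parameter at most $4/3$;
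\item[(iii)] $r\geq1$.
\end{enumerate}
Then
\begin{equation}\label{main-equ}
\int_S\theta_\ell\,dA\geq8\pi r(1+r^2).
\end{equation}
Equality holds if and only if $S$ is a sphere $\{t=\mathrm{const},\ R=r\}$.
\end{thm}

\begin{cor}\label{main cor}
Conjecture \ref{conj} holds for all axially symmetric shells, and for all null convex surfaces contained in $\{R\leq4/3\}$.
\end{cor}

\begin{rmk}\label{rmk-1}
We do not prove Conjecture \ref{conj} in full. The case left open is that of a surface with $r<1$ on a shell which is not axially symmetric and has a generator of impact parameter greater than $4/3$. Remark \ref{rmk-2} shows where the argument stops.
\end{rmk}

Null geodesics project to straight lines in $\R^3$, and their directions define a Gauss map $S\to\bS^2$. Working on the sphere of directions goes back to Hilbert's proof of the Minkowski inequality. It was used for flat shells in \cite{MS12}, and recently for mean convex surfaces in \cite{LL26}. In our setting the shape operator is not symmetric for the round metric, and the tilt of $S$ in time is arbitrary. We deal with both by means of an auxiliary function that solves the quasilinear equation \eqref{eq-pde}. It makes a certain symmetric tensor trace-free. The integral of the determinant of this tensor gives an inequality of Minkowski type, in which the quadratic term of the equation absorbs the tilt.

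Section \ref{sec-2} introduces the Gauss map, the formula for the energy and three divergence identities. In Section \ref{sec-3} we express energy and area through one measure $\fm$ and compare their densities. In Section \ref{sec-4} we construct the auxiliary function and prove Theorem \ref{main thm}, first for $r<1$ and then for $r\geq1$.

\section{Preliminaries}\label{sec-2}

The map $X=(Z,x)$ with $Z=Ve^{it}$ identifies anti-de Sitter space locally with the quadric $\la X,X\ra=-1$ in $\mathbb C\times\R^3$, where
\[
\la(Z,x),(Z',x')\ra=-\re(Z\bar Z')+x\cdot x'.
\]
In this model $\xi=(iZ,0)$, and null geodesics are straight lines. A dot and $|\cdot|$ refer to the Euclidean structure of $\R^3$, and $(v\otimes v')U=(v'\cdot U)v$. For an endomorphism $P$ of a plane, $\adj P=(\tr P)I-P$. Throughout, $S$ is null convex.

\subsection{The Gauss map of a null convex surface}$\ $

Write $k=(k_0,-\kappa\omega)$ with $\kappa=|k_0|>0$ and $\omega:S\to\bS^2$. Let $\cP=\omega^*T\bS^2$, whose fibers are the planes $\omega^\perp$. Decompose
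\[
x=\rho\,\omega+b,\qquad dx=\varpi\,\omega+\Theta,
\]
where $b$ and $\Theta$ take values in $\cP$, and set
\[
\beta=|b|,\qquad N=\sqrt{1+\beta^2},\qquad p=\rho/N,\qquad G=I-N^{-2}\,b\otimes b .
\]
Then $\beta$ is the impact parameter of the generator, and $V^2=N^2(1+p^2)$.

\begin{lem}\label{lem-gauss}
We have $\kappa=1/N$. The map $\Theta:TS\to\cP$ is an isomorphism, and the induced metric of $S$ is $\Theta\cdot G\Theta$. Define sections $w,y$ of $\cP$ by $\varpi=w\cdot\Theta$ and $y=w-\kappa p\,b$. Then
\begin{equation}\label{eq-xi}
\la\xi,dX\ra=N\,y\cdot\Theta,\qquad d\omega=N\,\Theta\circ\chi^\sharp ,
\end{equation}
where $\chi^\sharp$ is the endomorphism of $TS$ associated with $\chi$.
\end{lem}

\begin{proof}
The conditions $\la k,X\ra=0$ and $\la k,\xi\ra=-1$ give $k_0\bar Z=i-\kappa\rho$. Taking absolute values, $\kappa^2V^2=1+\kappa^2\rho^2$, and so $\kappa=1/N$.

Write $dZ=Nk_0\,\zeta$ with a complex $1$-form $\zeta$ on $S$. From $\la dX,k\ra=0$ we get $\re\zeta=-\varpi$. From $\la dX,X\ra=0$ we then get $\im\zeta=-\kappa\,b\cdot\Theta$. Hence
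\[
\la dX,dX\ra=|\Theta|^2+\varpi^2-|\zeta|^2=\Theta\cdot G\Theta .
\]
Since $S$ is spacelike, $\Theta$ is injective. Moreover,
\[
\la\xi,dX\ra=-\im(\bar Z\,dZ)=-N\im\big((i-p)\zeta\big)=N(\varpi-\kappa p\,b\cdot\Theta).
\]
Finally, $dk$ is orthogonal to $X$ and to $k$, so $dk=-dX\circ\chi^\sharp$ modulo $k$. The component of this equation in $\cP$ is $\kappa\,d\omega=\Theta\circ\chi^\sharp$.
\end{proof}

From now on we identify $TS$ with $\cP$ by $\Theta$. This orients $S$ and turns $\cP$-valued $1$-forms into endomorphisms of $\cP$; the form $\Theta$ becomes $I$. Let $d\mu$ be the Euclidean area form of $\cP$. Since $\det G=\kappa^2$,
\begin{equation}\label{eq-dA}
dA=\kappa\,d\mu,\qquad\text{so}\qquad \mu(S)\geq|S|,
\end{equation}
with equality only if $b\equiv0$. Let $L$ be the endomorphism $d\omega$, and put
\[
C=\adj L,\qquad \sigma=\tr L=\tr C,\qquad J=\det L .
\]
By \eqref{eq-xi}, $L$ and $C$ are self-adjoint and nonnegative with respect to $G$. In particular $J\geq0$. The Euler numbers of $TS\cong\omega^*T\bS^2$ show that $\omega$ has degree one. Therefore
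\begin{equation}\label{eq-degree}
\int_SJ\,d\mu=4\pi,
\end{equation}
and every regular value of $\omega$ has exactly one preimage.

\subsection{The energy of the shell}$\ $

The next formula removes the derivatives of $\ell$ from $E$. Its flat counterpart appears in \cite{MS12}.

\begin{prop}\label{prop-energy}
We have
\[
E=\int_S\big(1+p^2+y\cdot G^{-1}y\big)\,\sigma\,d\mu .
\]
\end{prop}

\begin{proof}
Along $S$ write $\xi=\frac12\ell+\frac12\psi k+\xi^T$ with $\xi^T$ tangent to $S$. Since $\la\xi,\xi\ra=-V^2$, we have
\[
\psi=V^2+\la\xi^T,\xi^T\ra=N^2(1+p^2+y\cdot G^{-1}y).
\]
As $\xi$ is a Killing field, $0=2\divg_S\xi=\theta_\ell-\psi\tr\chi^\sharp+2\divg_S\xi^T$. Integrate this identity and use $\tr\chi^\sharp\,dA=\kappa^2\sigma\,d\mu$.
\end{proof}

\subsection{Divergence identities}$\ $

Let $\nabla$ be the connection on $\cP$ pulled back from the round sphere. Differentiating $x=\rho\omega+b$ gives
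\begin{equation}\label{eq-deri}
\nabla b=I-\rho L,\qquad \nabla\rho=w+L^Tb .
\end{equation}

\begin{lem}\label{lem-div}
Every Lipschitz section $v$ of $\cP$ satisfies
\begin{align}
&\int_S\tr(C\,\nabla v)\,d\mu=0,\label{eq-div1}\\
&\int_S\big(\tr\nabla v+w\cdot Cv\big)\,d\mu=0,\label{eq-div2}\\
&\int_S\big(2\det\nabla v-|v|^2J\big)\,d\mu=0.\label{eq-div3}
\end{align}
\end{lem}

\begin{proof}
By approximation we may assume that $v$ is smooth. For $\cP$-valued forms put $[\alpha,\eta]=\alpha^1\wedge\eta^2-\alpha^2\wedge\eta^1$ in an oriented orthonormal frame. For $1$-forms $P,Q$ we have
\[
[P,Q]=\tr\big((\adj P)Q\big)\,d\mu,\qquad d[v,Q]=[\nabla v,Q]+[v,d^\nabla Q].
\]
The components in $\cP$ of $d(d\omega)=0$ and $d(dx)=0$ give $d^\nabla d\omega=0$ and $d^\nabla\Theta=\varpi\wedge d\omega$. Note that $[v,\varpi\wedge d\omega]=[v\otimes w,L]=w\cdot Cv\,d\mu$. Since $\bS^2$ has curvature $1$, we also have $[v,d^\nabla\nabla v]=-|v|^2J\,d\mu$. The three identities now follow from Stokes' theorem with $Q=d\omega$, $Q=\Theta$ and $Q=\nabla v$.
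\end{proof}

\section{The principal measure $\fm$}\label{sec-3}

\subsection{Energy and area as integrals against $\fm$}$\ $

Choose a measurable $G$-orthonormal eigenbasis $e_1,e_2$ of $C$, with eigenvalues $c_1,c_2\geq0$. For a $G$-unit vector $e$ put $e^*=Ge$. Then $C=\sum_ic_i\,e_i\otimes e_i^*$. We define a measure $\fm$ on the bundle of $G$-unit vectors by
\[
\int F\,d\fm=\int_S\big(c_1F(e_1)+c_2F(e_2)\big)\,d\mu .
\]
Its total mass $\int_S\sigma\,d\mu$ is positive by \eqref{eq-degree}.

Let $\hat b=b/\beta$; where $b=0$, let $\hat b$ be any unit vector in $\cP$. Every $G$-unit vector has the form
\[
e=N\cos\varphi\,\hat b+\sin\varphi\;\omega\times\hat b,\qquad
e^*=\kappa\cos\varphi\,\hat b+\sin\varphi\;\omega\times\hat b .
\]
Put $\upsilon=y\cdot e$. Then
\begin{equation}\label{eq-products}
b\cdot e=N\beta\cos\varphi,\qquad b\cdot e^*=\kappa\beta\cos\varphi,\qquad w\cdot e=\upsilon+p\beta\cos\varphi .
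\end{equation}
We introduce three vectors in $\R^2$:
\[
\bu=(p,\upsilon),\qquad \bn=(\beta\cos\varphi,1),\qquad
\bl=\frac2{1+N}\big(\sin^2\varphi+\kappa\cos^2\varphi,\,-\kappa\beta\cos\varphi\big).
\]
Thus $w\cdot e=\bn\cdot\bu$. From $(\sin^2\varphi+\kappa\cos^2\varphi)^2\leq\sin^2\varphi+\kappa^2\cos^2\varphi$ and $\kappa^2\beta^2=1-\kappa^2$ we obtain
\begin{equation}\label{eq-l}
|\bl|\leq\frac2{1+N}.
\end{equation}

\begin{prop}\label{prop-EA}
We have
\[
E\geq\int(1+|\bu|^2)\,d\fm,\qquad 2|S|=\int\bl\cdot\bu\,d\fm .
\]
\end{prop}

\begin{proof}
The inequality follows from Proposition \ref{prop-energy}, because $\upsilon^2\leq y\cdot G^{-1}y$.

For the identity take $v=b/(1+N)$. By \eqref{eq-deri},
\begin{equation}\label{eq-P}
\nabla v=P(I-\rho L),\qquad P=\frac1{1+N}\big(I-(1-\kappa)\,\hat b\otimes\hat b\big),\qquad \tr P=\kappa .
\end{equation}
Since $\tr(PL)=\tr(C\adj P)$, equations \eqref{eq-dA}, \eqref{eq-div2} and \eqref{eq-products} give
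\begin{align*}
|S|&=\int_S\big(\rho\tr(C\adj P)-w\cdot Cv\big)\,d\mu\\
&=\int\frac{Np(\cos^2\varphi+\kappa\sin^2\varphi)-(\upsilon+p\beta\cos\varphi)\,\kappa\beta\cos\varphi}{1+N}\,d\fm .
\end{align*}
As $N-\kappa\beta^2=\kappa$, the integrand equals $\frac12\bl\cdot\bu$.
\end{proof}

The next two lemmas handle axial symmetry and the case of equality.

\begin{lem}\label{lem-axi}
If $\cN$ is axially symmetric, then $e_1,e_2$ can be chosen so that $\sin\varphi\cos\varphi=0$ wherever $b\neq0$.
\end{lem}

\begin{proof}
Extend $k$ to $\cN$ as the null generator with $\la k,\xi\ra=-1$. Then $\omega$ is constant along generators and is equivariant under the rotations. The rotation field $\Omega$ is tangent to $\cN$, so at a point of $S$ we have $\Omega=U+\lambda k$ with $U\in TS$ and $\lambda\in\R$. From $\la\Omega,k\ra=0$ we get $(\mathbf e\times x)\cdot\omega=0$. Hence
\[
\Theta(U)=\mathbf e\times x,\qquad d\omega(U)=\mathbf e\times\omega .
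\]
Suppose $b\neq0$. Then $\mathbf e$ lies in the plane spanned by $\omega$ and $b$, so both vectors are multiples of $\omega\times b$. They cannot both vanish, because $x$ and $\omega$ are independent. If the first vanished, then $U=0$ and the second would vanish too. So the first is nonzero, and $\omega\times b$ is an eigenvector of $L$. The $G$-orthogonal vector $b$ is then an eigenvector as well.
\end{proof}

\begin{lem}\label{lem-rigid}
If $b\equiv0$ and $\upsilon=0$ almost everywhere with respect to $\fm$, then $S$ is a sphere $\{t=\mathrm{const},\ R=r\}$.
\end{lem}

\begin{proof}
By \eqref{eq-deri}, $\rho L=I$. So $\rho>0$, $c_1=c_2>0$, and $\omega$ is a diffeomorphism. It follows that $w=y=0$. Now $\rho$ is constant by \eqref{eq-deri}, and $t$ is constant by \eqref{eq-xi}.
\end{proof}

\subsection{Two pointwise inequalities}$\ $

The failure of $C$ to be symmetric enters through the function
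\[
q=\frac4{|e^*|^2}-|e|^2 .
\]
It equals $3$ where $b=0$.

\begin{lem}\label{lem-q}
Every $z\in\cP$ satisfies
\[
|z|^2+2(z\cdot e)(z\cdot e^*)\geq q\,(z\cdot e^*)^2 .
\]
\end{lem}

\begin{proof}
Let $z'$ and $e'$ be the components of $z$ and $e$ orthogonal to $e^*$. Since $e\cdot e^*=1$, the left side equals
\[
\frac{3(z\cdot e^*)^2}{|e^*|^2}+|z'|^2+2(z\cdot e^*)(z'\cdot e')\geq\Big(\frac3{|e^*|^2}-|e'|^2\Big)(z\cdot e^*)^2 .
\]
It remains to note that $|e'|^2=|e|^2-|e^*|^{-2}$.
\end{proof}

\begin{lem}\label{lem-key}
Suppose that $\beta\leq4/3$ or that $\sin\varphi\cos\varphi=0$. Then $q>2$, and
\begin{equation}\label{eq-key}
|\bu|^2\geq\frac2q(\bn\cdot\bu)^2+(\bl\cdot\bu)^2\qquad\text{for all }\bu\in\R^2 .
\end{equation}
\end{lem}

\begin{proof}
Put $j=\kappa^2\beta^2\cos^2\varphi\in[0,1)$. Then $|e^*|^2=1-j$ and $|e|^2=|\bn|^2=1+N^2j$, so
\[
\delta:=q-2|\bn|^2=\frac4{1-j}-3(1+N^2j).
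\]
If $\delta>0$, then $q>2$, and $I-\frac2q\bn\otimes\bn$ is positive definite with inverse $I+\frac2\delta\bn\otimes\bn$. By the Cauchy--Schwarz inequality it is thus enough to prove
\begin{equation}\label{eq-key2}
\delta>0,\qquad |\bl|^2+\frac2\delta(\bl\cdot\bn)^2\leq1 .
\end{equation}
A direct computation gives
\[
\bl\cdot\bn=\frac2{1+N}\,\kappa\beta(N-1)\cos\varphi\sin^2\varphi .
\]

If $\cos\varphi=0$, then $\delta=1$. If $\sin\varphi=0$, then $\delta=N^2$. In both cases $\bl\cdot\bn=0$, and \eqref{eq-key2} follows from \eqref{eq-l}.

If $\beta\leq4/3$, then $N\leq5/3$ and $\kappa\beta\leq4/5$. Therefore
\[
\delta\geq\frac4{1-j}+\frac{25}3(1-j)-\frac{34}3\geq\frac{20}{\sqrt3}-\frac{34}3>\frac15 .
\]
Using \eqref{eq-l} and $\cos^2\varphi\sin^4\varphi\leq\frac4{27}$, we find
\[
|\bl|^2+\frac2\delta(\bl\cdot\bn)^2\leq\frac4{(1+N)^2}\Big(1+10\cdot\frac{16}{25}\cdot\frac4{27}(N-1)^2\Big)\leq\frac{4N}{(1+N)^2}\leq1 .\qedhere
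\]
\end{proof}

\section{Penrose inequality in anti-de Sitter space}\label{sec-4}

\subsection{The auxiliary function $u$}$\ $

Let $\tau>0$ and $u\in C^\infty(\bS^2)$. We evaluate the derivatives of $u$ at $\omega$, and define a section $z$ and a \emph{symmetric} endomorphism $W$ of $\cP$ by
\[
z=b+\nabla u,\qquad W=\nabla^2u+(\tau-\rho)I-\frac1{8\tau}\big(3|z|^2I-2\,z\otimes z\big).
\]

\begin{lem}\label{lem-identity}
For all $\tau$ and $u$,
\begin{equation}\label{eq-identity}
\begin{split}
\int_SJ\det W\,d\mu={}&\mu(S)+4\pi\tau^2-\tau\int_S\sigma\,d\mu+\frac3{64\tau^2}\int_S|z|^4J\,d\mu\\
&+\int_S\Big(w\cdot Cz+\frac{\sigma|z|^2+2\,z\cdot Cz}{8\tau}\Big)\,d\mu .
\end{split}
\end{equation}
\end{lem}

\begin{proof}
Put $M=\tau I-\frac1{8\tau}(3|z|^2I-2z\otimes z)$. By \eqref{eq-deri}, $\nabla z=I+(\nabla^2u-\rho I)L$. Hence $WL=\nabla z-I+ML$. Since $\adj(ML)=C\adj M$, taking determinants gives
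\[
J\det W=\det\nabla z+1+J\det M-\tr\nabla z-\tr(C\adj M)+\tr\big(C(\adj M)\nabla z\big).
\]
Here
\[
\adj M=\tau I-\frac{|z|^2I+2\,z\otimes z}{8\tau},\qquad \det M=\tau^2-\frac{|z|^2}2+\frac{3|z|^4}{64\tau^2}.
\]
Observe that $(\adj M)\nabla z=\nabla\big(\tau z-\frac1{8\tau}|z|^2z\big)$. So the last term in $J\det W$ integrates to zero by \eqref{eq-div1}. By \eqref{eq-div3}, the integral of $\det\nabla z$ cancels that of $-\frac12|z|^2J$. The remaining terms give \eqref{eq-identity} by \eqref{eq-degree} and \eqref{eq-div2}.
\end{proof}

We would like $W$ to be trace-free, that is,
\begin{equation}\label{eq-pde}
\Delta u+2(\tau-\rho)-\frac1{2\tau}|\nabla u+b|^2=0 .
\end{equation}
Since $\omega$ need not be a diffeomorphism, we solve this equation approximately.

\begin{lem}\label{lem-pde}
There are $u_i\in C^\infty(\bS^2)$, and numbers $\tau_i$ in a compact subset of $(0,\infty)$, such that the corresponding tensors $W_i$ satisfy
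\[
\limsup_{i\to\infty}\int_SJ\det W_i\,d\mu\leq0 .
\]
\end{lem}

\begin{proof}
Almost every point of $\bS^2$ has exactly one preimage under $\omega$. So $\rho$ and $b$ define a bounded measurable function and vector field on $\bS^2$, which we denote by the same letters. Applying \eqref{eq-div1} to $v=b$ gives $\int_S(\sigma-2\rho J)\,d\mu=0$. Hence $\rho$ has positive mean value on $\bS^2$. Choose smooth, uniformly bounded $\rho_i,b_i$ on $\bS^2$ that converge to $\rho,b$ almost everywhere. We may assume that the mean values $\bar\rho_i$ are bounded below by a positive constant.

For $\tau>0$ consider the operator
\[
\mathcal L_\tau\phi=-\Delta\phi+\frac1\tau\,b_i\cdot\nabla\phi+\Big(1-\frac{\rho_i}\tau-\frac{|b_i|^2}{4\tau^2}\Big)\phi
\]
on $\bS^2$. It has a real principal eigenvalue $\lambda(\tau)$, which is the only eigenvalue with a positive eigenfunction $\phi$; see \cite[Section 4]{AMS08}. This uniqueness, together with the Harnack inequality and elliptic estimates, shows that $\lambda(\tau)$ is continuous in $\tau$. The function $u=-2\tau\log\phi$ satisfies
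\[
\Delta u+2(\tau-\rho_i)-\frac1{2\tau}|\nabla u+b_i|^2=2\tau\lambda(\tau).
\]
Integration over $\bS^2$ gives $\lambda(\bar\rho_i)\leq0$. On the other hand, there is $\tau_*>\sup_i\bar\rho_i$ for which the zeroth order coefficient of $\mathcal L_{\tau_*}$ is positive for all $i$. Evaluating at a maximum of $\phi$ gives $\lambda(\tau_*)>0$. Thus $\lambda(\tau_i)=0$ for some $\tau_i\in[\bar\rho_i,\tau_*]$. Let $u_i$ be the corresponding function.

The coefficients of the operators $\mathcal L_{\tau_i}$ are uniformly bounded. The Harnack inequality and the $W^{2,4}$ estimates \cite[Chapters 8 and 9]{GT01} therefore bound $\nabla u_i=-2\tau_i\nabla\phi/\phi$ uniformly. Consequently
\[
\tr W_i=2(\rho_i-\rho)+\frac{|\nabla u_i+b_i|^2-|\nabla u_i+b|^2}{2\tau_i}\longrightarrow0\quad\text{in }L^2(\bS^2).
\]
Since $W_i$ is symmetric, $\det W_i\leq\frac14(\tr W_i)^2$. The claim follows from $J\geq0$ and the area formula for $\omega$.
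\end{proof}

\subsection{An inequality of Minkowski type}$\ $

\begin{prop}\label{prop-mink}
If $q$ has a positive lower bound $\fm$-almost everywhere, then
\begin{equation}\label{eq-mink}
Y:=\int\Big(1+\frac2q(\bn\cdot\bu)^2\Big)\,d\fm\geq\sqrt{16\pi\mu(S)} .
\end{equation}
\end{prop}

\begin{proof}
The last integral in \eqref{eq-identity} is the $\fm$-integral of
\[
(w\cdot e)(z\cdot e^*)+\frac{|z|^2+2(z\cdot e)(z\cdot e^*)}{8\tau}.
\]
By Lemma \ref{lem-q}, this is at least
\[
(w\cdot e)(z\cdot e^*)+\frac q{8\tau}(z\cdot e^*)^2\geq-\frac{2\tau}q(w\cdot e)^2=-\frac{2\tau}q(\bn\cdot\bu)^2 .
\]
Dropping the nonnegative quartic term in \eqref{eq-identity}, we obtain
\[
\int_SJ\det W\,d\mu\geq\mu(S)+4\pi\tau^2-\tau Y\geq\tau\big(\sqrt{16\pi\mu(S)}-Y\big).
\]
Now apply Lemma \ref{lem-pde}.
\end{proof}

\subsection{Proof of Theorem \ref{main thm} for $r<1$}$\ $

Assume (i) or (ii). By Lemma \ref{lem-axi}, we may choose the eigenbasis so that the hypothesis of Lemma \ref{lem-key} holds $\fm$-almost everywhere. Proposition \ref{prop-EA}, inequality \eqref{eq-key} and the Cauchy--Schwarz inequality give
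\[
E\geq Y+\int(\bl\cdot\bu)^2\,d\fm\geq Y+\frac{4|S|^2}{\int d\fm}\geq Y+\frac{4|S|^2}Y .
\]
By \eqref{eq-mink} and \eqref{eq-dA},
\[
Y\geq\sqrt{16\pi\mu(S)}\geq8\pi r>8\pi r^2=2|S| .
\]
The function $Y\mapsto Y+4|S|^2/Y$ is strictly increasing on $[2|S|,\infty)$. Hence
\[
E\geq8\pi r+\frac{64\pi^2r^4}{8\pi r}=8\pi r(1+r^2).
\]

If equality holds, then $\mu(S)=|S|$, so $b\equiv0$. In this case $q=3$, $\bn=(0,1)$ and $\bl=(1,0)$, and the two sides of \eqref{eq-key} differ by $\upsilon^2/3$. So $\upsilon=0$ almost everywhere with respect to $\fm$, and Lemma \ref{lem-rigid} applies. Conversely, the sphere $\{t=\mathrm{const},\ R=r\}$ has $\theta_\ell=2(1+r^2)/r$, and so gives equality for every $r>0$. \qed

\subsection{Proof of Theorem \ref{main thm} for $r\geq1$}$\ $

Here we use neither (i) nor (ii). Put
\[
a=3r+\frac1r,\qquad a_0=r^3-r\geq0 .
\]
For every $s>0$,
\begin{equation}\label{eq-tangent}
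2(1+s^2)-as+\frac{a_0}s=\frac{(s-r)^2}s\Big(2s+r-\frac1r\Big)\geq0 .
\end{equation}
Let $S_+$ be the subset of $S$ where $R+\rho\geq\frac49r(1+N)$, and let $S_-=S\setminus S_+$. Define
\[
B=\begin{cases}
\dfrac1{R+\rho}\Big(\sin^2\varphi+\dfrac\kappa R\big(p\cos^2\varphi-\upsilon\beta\cos\varphi\big)\Big)&\text{over }S_+,\\[3mm]
\dfrac9{4r}\cdot\dfrac{\sin^2\varphi+\kappa\cos^2\varphi}{1+N}&\text{over }S_- .
\end{cases}
\]

\begin{lem}\label{lem-B}
We have $\int B\,d\fm\leq4\pi$.
\end{lem}

\begin{proof}
We apply \eqref{eq-div1} to the Lipschitz section $v=b/\max\{R+\rho,\frac49r(1+N)\}$.

On $S_+$ we have $R>0$ and $R\nabla R=\rho w+b$. Together with \eqref{eq-deri}, this gives
\[
\nabla(R+\rho)=\frac{(R+\rho)w+b}R+L^Tb .
\]
Using $LC=JI$ and $\beta^2=R^2-\rho^2$, we find that almost everywhere on $S_+$
\[
\tr(C\nabla v)=\frac1{R+\rho}\Big(\sigma-\frac{w\cdot Cb}R-\frac{b\cdot Cb}{R(R+\rho)}\Big)-J .
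\]
By \eqref{eq-products} and $\kappa p\beta^2=\rho-\kappa p$, the right side equals $\sum_ic_iB(e_i)-J$.

On $S_-$, equation \eqref{eq-P} gives
\[
\tr(C\nabla v)=\sum_ic_iB(e_i)-\frac{9p}{4r}J .
\]
There $2\rho\leq R+\rho\leq\frac89rN$, so $p\leq\frac49r$. The lemma now follows from \eqref{eq-degree}.
\end{proof}

\begin{lem}\label{lem-large}
For every value of $\upsilon$ and $\varphi$,
\[
F:=1+|\bu|^2+a_0B-\frac a2\,\bl\cdot\bu\geq0,
\]
and $F>0$ wherever $b\neq0$.
\end{lem}

\begin{proof}
Over $S_-$ we have $B\geq\frac9{4r}(1+N)^{-2}$. Completing the square and using \eqref{eq-l},
\[
(1+N)^2F\geq(1+N)^2+\frac{9a_0}{4r}-\frac{a^2}4=(1+N)^2-4+\frac{1-r^{-2}}4 .
\]
This proves the lemma over $S_-$.

Over $S_+$ put
\[
\alpha=\frac{ap}{1+N}-\frac{a_0}{R+\rho},\qquad \gamma=\frac a{1+N}-\frac{a_0}{R(R+\rho)} .
\]
Then $F=1+p^2+\upsilon^2-\alpha\sin^2\varphi-\gamma\kappa(p\cos^2\varphi-\upsilon\beta\cos\varphi)$. Minimizing over $\upsilon$ and using $1+p^2=\kappa^2V^2$, we get
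\[
F\geq(1+p^2-\alpha)\sin^2\varphi+\kappa^2f(\gamma)\cos^2\varphi,\qquad
f(\gamma):=V^2-\gamma\rho-\frac{\gamma^2\beta^2}4 .
\]
We show that $1+p^2-\alpha$ and $f(\gamma)$ are nonnegative, and positive if $N>1$.

\emph{The first coefficient.} If $p\leq0$, then $\alpha\leq0$. Let $p>0$ and $\bar p=\max\{p,1\}$. Since
\[
R^2=N^2p^2+N^2-1\leq(2N^2-1)\bar p^2\leq N^4\bar p^2,
\]
we have $R+\rho\leq N(1+N)\bar p$. Apply \eqref{eq-tangent} with $s=\sqrt N\,\bar p$ to obtain
\[
\alpha\leq\frac p{\bar p}\cdot\frac1{1+N}\Big(a\bar p-\frac{a_0}{N\bar p}\Big)
\leq\frac p{\bar p}\cdot\frac{2(1+N\bar p^2)}{(1+N)\sqrt N}
\leq\frac p{\bar p}(1+\bar p^2)\leq1+p^2 .
\]
The third inequality is strict if $N>1$.

\emph{The second coefficient, for $\gamma\geq0$.} The function $f$ is concave and $f(0)>0$. Since $\rho^2+\beta^2V^2=R^2N^2$, it vanishes at $\gamma_+=2V^2/(\rho+RN)>0$. Using $R+\rho\leq R(1+N)$ and \eqref{eq-tangent} with $s=R$, we find
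\[
\gamma\leq\frac1{1+N}\Big(a-\frac{a_0}{R^2}\Big)\leq\frac{2V^2}{R(1+N)}\leq\gamma_+ .
\]
The last inequality is strict if $N>1$, since then $\rho<R$.

\emph{The second coefficient, for $\gamma<0$.} From $a\geq3r$, $a_0\leq r^3$ and the definition of $S_+$,
\[
0<(1+N)|\gamma|\leq r\Big(\frac{9r}{4R}-3\Big).
\]
Thus $R<\frac34r$, and $\rho\geq\frac89r-R>0$. The definition of $S_+$ also gives $r\leq\frac{9R}{2(1+N)}\leq\frac94R$. Since $\beta(1+N)^{-2}\leq\sqrt3/9<1/5$ for all $N\geq1$,
\[
|\gamma|\beta\leq\frac{33}{16}\cdot\frac92\cdot\frac{\beta R}{(1+N)^2}<2R .
\]
Hence $f(\gamma)\geq V^2-R^2>0$.
\end{proof}

Integrating Lemma \ref{lem-large} against $\fm$, and using Proposition \ref{prop-EA} and Lemma \ref{lem-B}, we conclude that
\[
E\geq a|S|-4\pi a_0=8\pi r(1+r^2).
\]

Suppose that equality holds. Then $F=0$ almost everywhere with respect to $\fm$, so $b=0$ on the nonempty open set $\{\sigma>0\}$. On this set \eqref{eq-deri} gives $\rho\sigma=2$. The set is therefore also closed, and $b\equiv0$. Now $F$ is the sum of $\upsilon^2$ and a function independent of $\upsilon$, which is nonnegative by Lemma \ref{lem-large}. So $\upsilon=0$ almost everywhere with respect to $\fm$, and Lemma \ref{lem-rigid} completes the proof of Theorem \ref{main thm}. \qed

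Corollary \ref{main cor} follows, because $\beta\leq R$ on $S$.

\begin{rmk}\label{rmk-2}
Hypotheses (i) and (ii) are used only through Lemma \ref{lem-key}. It suffices that at each point of $S$ either $\beta\leq4/3$ or $b$ is an eigenvector of $L$. If $N$ is large and $e$ is oblique to $b$, then $q<0$, and the last integrand in \eqref{eq-identity} need not be bounded below in $z$. This is the obstruction in the case described in Remark \ref{rmk-1}. In that case Proposition \ref{prop-EA} and \eqref{eq-l} still give $E\geq4|S|$, which is \eqref{main-equ} up to the factor $2r/(1+r^2)$.
\end{rmk}

\begin{rmk}
The obstruction disappears when the cosmological constant vanishes. In Minkowski space one has $k=(1,-\omega)$, $G=I$, $d\mu=dA$, $q=3$ and $E=\int_S(1+|w|^2)\sigma\,dA$. Lemmas \ref{lem-div}, \ref{lem-identity} and \ref{lem-pde} are unchanged, and the proof of Proposition \ref{prop-mink} gives $E\geq8\pi r$ for every null convex surface.
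\end{rmk}

\end{document}
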